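\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\bA{\mathbf{A}}
\def\sS{\mathsf{S}}
\def\la{\langle}
\def\ra{\rangle}
\def\qc{{\rm qc}}
\def\eff{{\rm eff}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Homogenization with arbitrary perturbations in coefficients:\\ the $G$-closure problem is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\begin{quote}
\noindent{\bf Abstract.} We let the coefficients of a second order elliptic operator vary arbitrarily in a given finite set and ask which operators with constant coefficients arise as resolvent limits. For the leading coefficients this is the $G$-closure problem. The first part of our results shows that it has no general solution: there is a fixed finite set of integer conductivity matrices in dimension $32$ such that no algorithm recognizes the rational matrices in its $G$-closure. More precisely, every effectively closed subset of $[0,1]$ is the section of such a $G$-closure by one fixed parabola. The same holds for first order perturbations of the matrix Laplacian in a planar domain and for quasiconvex hulls of finite sets of $30\times2$ matrices. The second part shows that in every dimension the $G$-closure of finitely many rational matrices can be computed with any prescribed accuracy. In particular, no other subsets of $[0,1]$ occur as sections.
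\end{quote}}

\section{Introduction}

Homogenization theory replaces an operator with finely varying coefficients by a simpler one. For periodic coefficients the limit is found from a cell problem, and the resolvents converge in the operator norm with the sharp rate, see \cite{ZKO}, \cite{BS}, \cite{ZhP}.

Borisov \cite{Bor} asked what remains when the coefficients depend on the small parameter arbitrarily: when is there a norm resolvent limit, and how can it be determined? He answered this for bounded perturbations of the lower order terms, with the resolvent acting from the dual of the form domain into the form domain. For a potential his criterion is the uniform convergence of local mean values. Hence the constant limits of potentials with values in a finite set fill exactly the convex hull of this set.

The corresponding question for the leading coefficients is one of the oldest in the subject. Given finitely many conductivity matrices, or phases, one wants to describe all homogenized matrices obtainable by mixing them. This set is called the $G$-closure. It is known for two isotropic phases, by the work of Lurie and Cherkaev and of Murat and Tartar, and for several other families; see the books \cite{Mil}, \cite{Tar}. The problem is closely related to finding the quasiconvex hull of a set of matrices \cite{Mu}. The known negative results exclude particular methods. \v{S}ver\'ak \cite{Sv} showed that rank-one convexity does not imply quasiconvexity. Milton \cite[Ch.~31]{Mil} deduced that laminates do not produce all elastic composites. Kristensen \cite{Kri} proved that quasiconvexity has no local characterization.

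We prove that no general method exists. Membership in the $G$-closure is algorithmically undecidable, even for one fixed set of phases in the scalar conductivity equation. The same phenomenon occurs for the lower order perturbations of \cite{Bor} once the resolvents are compared in $L_2$. We also prove a positive counterpart: the $G$-closure can always be approximated algorithmically, with a guaranteed error. We are not aware of earlier results of either kind.

Section~2 contains the statements and their discussion, and Section~3 gives examples. In Section~4 we construct the quasiconvex hulls, and in Section~5 we pass to resolvents. The approximation algorithm is given in Section~6.

\section{Problem and main results}

\subsection{Problem}

Let $\cA$ be a finite set of real symmetric positive definite $d\times d$ matrices. For a measurable field $A$ on $\R^d$ with values in $\cA$, or for a constant positive definite matrix $A$, let $\cH(A)=-\Div A\nabla$ be the self-adjoint operator in $L_2(\R^d)$ defined by its form on $W_2^1(\R^d)$. We want to know which operators $\cH(A^0)$ with constant $A^0$ are resolvent limits of operators with $\cA$-valued coefficients.

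We write $\la f\ra_Q$ for the mean value of $f$ over $Q$, and $\la f\ra$ for the mean over the unit cube. Periodic means $\Z^d$-periodic, and periodic test functions belong to $W^1_{2,loc}$. Matrices carry the Euclidean norm. The effective matrix of a periodic field $A$ is given by
\[
A^{\eff}\xi\cdot\xi=\min_{\theta\ \text{periodic}}\la A(\xi+\nabla\theta)\cdot(\xi+\nabla\theta)\ra .
\]
The \emph{$G$-closure} $G(\cA)$ is the closure of the set of effective matrices of periodic $\cA$-valued fields. It is classical that $A^0\in G(\cA)$ if and only if $\cH(A^0)$ is a strong resolvent limit of operators with $\cA$-valued coefficients; see \cite[Ch.~5]{ZKO} and \cite{Ra}.

A subset of a Euclidean space is \emph{effectively closed} if its complement is the union of a list of open balls, with rational centres and radii, produced by an algorithm. The list may be infinite.

\subsection{Operators and hulls}

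The \emph{quasiconvex hull} of a finite set $K\subset\R^{n\times2}$ is
\[
K^{\qc}:=\Big\{\bar F:\ \inf_{\varphi\ \text{periodic}}\la\dist^2(\bar F+\nabla\varphi,K)\ra=0\Big\};
\]
for equivalent definitions see \cite[Sect.~4]{Mu}. It is contained in $\conv K$. We shall use the following standard observation, where $Q$ is a square and $u_j\in W_2^1(Q;\R^n)$:
\begin{equation}\label{cut}
u_j\to\bar Fz\ \text{ and }\ \dist(\nabla u_j,K)\to0\ \text{ in }L_2(Q)\quad\Longrightarrow\quad \bar F\in K^{\qc}.
\end{equation}
To see this, take $\varphi=\chi\,(u_j-\bar Fz)$ with a cut-off $\chi\in C_0^\infty(Q)$, let $j\to\infty$, and then let $\chi\uparrow1$.

From now on $n=30$. For $t\in\R$, let $F_t$ be the $30\times2$ matrix with the following rows. Rows $1$--$8$ equal $\frac19(1,0)$, rows $9$--$16$ equal $\frac19(0,1)$, and rows $17$--$24$ equal $\frac19(1,1)$. Rows $25$--$28$ vanish, and the last two rows form the block $\frac89tI$.

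With $F\in\R^{30\times2}$ we associate a symmetric positive definite $32\times32$ matrix $\bA(F)$:
\[
\bA(F)\xi\cdot\xi:=|\xi'-F^T\xi''|^2+|\xi''|^2,\qquad \xi=(\xi',\xi'')\in\R^2\times\R^{30}.
\]
The matrices $A_t:=\bA(F_t)$ form a parabola with rational coefficients.

We also consider a planar system. Let $\Omega\subset\R^2$ be a bounded domain with a $C^2$ boundary, and let $F$ be a bounded measurable $\R^{30\times 2}$-valued function. By $\cL(F)$ we denote the self-adjoint operator in $L_2(\Omega;\mathbb C^{31})$ with the form
\[
\mathfrak l_F[U]:=\|\nabla u-vF\|^2_{L_2(\Omega)}+\|\nabla v\|^2_{L_2(\Omega)},\qquad U=(u,v)\in W_2^1(\Omega;\mathbb C^{30}\times\mathbb C).
\]
Its differential expression is
\[
-\Delta+\sum_{j=1}^2\Big(\frac{\partial}{\partial z_j}P_j-P_j^T\frac{\partial}{\partial z_j}+P_j^TP_j\Big),\qquad P_j(u,v):=(vFe_j,0).
\]
This is a perturbation of the Neumann Laplacian of exactly the type studied in \cite{Bor}.

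\subsection{Main results}

In the first three theorems, $S$ is an arbitrary non-empty effectively closed subset of $[0,1]$.

\begin{theorem}\label{th1}
There is a finite set $\cA$ of symmetric positive definite $32\times32$ matrices with integer entries such that
\[
\{t\in\R:\ A_t\in G(\cA)\}=S.
\]
For $t\in S$ there is an $\cA$-valued field $A$ such that
\begin{equation}\label{rate}
\big\|(\cH(A(\cdot/\e))+1)^{-1}-(\cH(A_t)+1)^{-1}\big\|_{L_2\to L_2}\leqslant C\e .
\end{equation}
For $t\notin S$, the operator $\cH(A_t)$ is not even a strong resolvent limit of operators with $\cA$-valued coefficients.
\end{theorem}

The second theorem shows that two space dimensions and lower order perturbations are enough for systems.

\begin{theorem}\label{th2}
There is a finite set $K\subset\Z^{30\times2}$ with the following property. For $t\in S$ there is a $K$-valued field $F$ on $\R^2$ such that, for small $\e$,
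\[
\big\|(\cL(F(\cdot/\e))+1)^{-1}-(\cL(F_t)+1)^{-1}\big\|_{L_2\to L_2}\leqslant C\e .
\]
For $t\notin S$, the operator $\cL(F_t)$ is not a strong resolvent limit of operators $\cL(F^j)$ with $K$-valued $F^j$.
\end{theorem}

Both theorems are derived from the next one.

\begin{theorem}\label{th3}
There is a finite set $K\subset\Z^{30\times2}$ such that:

{\rm(i)} for each $t\in S$ there is a Lipschitz map $u:\R^2\to\R^{30}$ with $\nabla u\in K$ almost everywhere and with $u(z)-F_tz$ bounded;

{\rm(ii)} $\dist(F_t,K^{\qc})\geqslant\frac1{10}\min\{1,\dist(t,S)\}$ for all $t\in\R$.

\noindent In particular, $F_t\in K^{\qc}$ if and only if $t\in S$.
\end{theorem}

The last theorem goes in the opposite direction.

\begin{theorem}\label{th4}
For each $d$ there is an algorithm with the following input and output. It takes a finite set $\cA$ of rational symmetric positive definite $d\times d$ matrices and a rational $\delta>0$. It returns a finite set of rational matrices at Hausdorff distance at most $\delta$ from $G(\cA)$. Moreover, $G(\cA)$ is effectively closed.
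\end{theorem}

The preimage of an effectively closed set under a polynomial map with rational coefficients is effectively closed. Thus, by Theorems~\ref{th1} and~\ref{th4}, \emph{a non-empty subset of $[0,1]$ has the form $\{t:A_t\in G(\cA)\}$ with a finite rational $\cA$ if and only if it is effectively closed.}

\subsection{Discussion}

Undecidability is often obtained from tilings, starting with Berger \cite{Be}. This is how non-computable entropies \cite{HM} and the undecidability of the spectral gap \cite{CPW} were established. In those problems a lattice is given in advance. Our problem has no length scale. A mixture may use infinitely many scales, different at different points, and the constraints need to hold only in the limit.

The main step is therefore to make the phases create a lattice. We use three labels in $\Z_9$, which oscillate in three directions and are tied by an approximate addition law. The weak continuity of minors makes the labels pairwise independent. This leads to a dichotomy: on each scale the labels are either spread out or completely ordered. On the scale where the transition occurs they have to form an exact square lattice. The remaining components of the gradient then draw a tiling on this lattice.

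Several ingredients are borrowed. The three directions are those of \v{S}ver\'ak's example \cite{Sv}. Lemma~\ref{ind} is a self-correction argument in the spirit of \cite{BLR}, and Lemma~\ref{clock} is a variant of the Hyers stability theorem \cite{Hy}. Tiles are stored in incompatible gradients, as in the two-well rigidity of Ball and James, see \cite{Mu}. Beatty sequences with carries were used for tilings by Kari \cite{Ka}. The map $\bA$ comes from the transformation rule for conductivities under a change of variables. In Section~6 we average over random grids, as in \cite{NTV}, and mollify an approximate subsolution, as in Krylov's method \cite{Kr}.

The results have the following limits. The phases are anisotropic and cannot be rotated, their volume fractions are free, and their number is very large. We did not try to minimize the numbers $30$ and $32$, and we prove no undecidability for the scalar equation in dimensions two and three. The algorithm of Theorem~\ref{th4} is not practical.

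\section{Examples}

Let $H\subset\{1,2,\ldots\}$ be the set of numbers of those Turing machines which halt on the empty input.

\subsection{Halting problem}

The set $S=\{0\}\cup\{2^{-k}:k\geqslant1,\ k\notin H\}$ is effectively closed. For the corresponding \emph{fixed} set $\cA$, the rational matrix $A_{2^{-k}}$ belongs to $G(\cA)$ if and only if the $k$th machine runs forever. Hence no algorithm decides membership in $G(\cA)$. By Theorem~\ref{th4}, non-membership can always be certified, so the problem is $\Pi^0_1$-complete. Likewise, no algorithm decides whether $\cL(F_t)$ with rational $t$ is a norm resolvent limit in Theorem~\ref{th2}.

For the hull more is true. By Theorem~\ref{th3}, the distance from $F_{2^{-k}}$ to $K^{\qc}$ is zero for $k\notin H$ and at least $2^{-k}/20$ for $k\in H$. So, in contrast to $G(\cA)$, the set $K^{\qc}$ cannot even be approximated algorithmically in the Hausdorff metric.

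\subsection{Non-computable optimal bound}

Let $\rho:=1-\sum_{k\in H}4^{-k}$. This number is not computable, but it is the limit of a computable non-increasing sequence of rationals. Hence $S=[0,\rho]$ is effectively closed. For the corresponding integer phases, the optimal bound $\max\{t:A_t\in G(\cA)\}$ equals $\rho$.

\subsection{Cantor set}

Let $S$ be the middle-thirds Cantor set. A semialgebraic set meets a parabola in finitely many points and arcs. Hence $G(\cA)$ is not semialgebraic. It cannot be described by finitely many polynomial inequalities, even with arbitrary real coefficients, auxiliary variables and quantifiers. The same is true for $K^{\qc}$.

\section{Quasiconvex hulls of finite sets}

In this section we prove Theorem~\ref{th3}. We write $z=(x,y)$.

\subsection{Tilings}

A \emph{tiling system} is a finite alphabet $\Sigma$ together with a list of admissible $2\times2$ blocks of letters. A \emph{tiling} is an array $(\tau_{ik})\in\Sigma^{\Z^2}$ in which every block $(\tau_{i+p,k+q})_{p,q\in\{0,1\}}$ is admissible. We use the following theorem of Aubrun and Sablik \cite{AS} and of Durand, Romashchenko and Shen \cite{DRS}. Our formulation differs from theirs only by the usual recoding of local rules into $2\times2$ blocks.

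\smallskip
\emph{Let $X\subseteq\{0,1\}^{\Z}$ consist of all sequences avoiding a list of finite words produced by an algorithm. Then there are a tiling system and a map $\alpha:\Sigma\to\{0,1\}$ such that the arrays $\alpha(\tau_{ik})$ obtained from tilings are exactly the arrays of the form $\alpha(\tau_{ik})=\alpha_i$ with $(\alpha_i)\in X$.}

\begin{lemma}\label{tile}
There are a tiling system and maps $\alpha,\beta:\Sigma\to\{0,1\}$ with the following properties. In every tiling, $\alpha(\tau_{ik})=\alpha_i$ depends only on $i$ and $\beta(\tau_{ik})=\beta_k$ depends only on $k$. There is $s\in S$ such that the sum of any $m$ consecutive $\alpha_i$, and of any $m$ consecutive $\beta_k$, differs from $sm$ by at most $3$. Each $s\in S$ arises from some tiling.
\end{lemma}

\begin{proof}
For a binary word $w$, let $J(w)$ be the set of $s\in[0,1]$ such that the sum of any $m$ consecutive letters of $w$ differs from $sm$ by at most $1$, for every $m$. This set is empty or is a closed interval with rational endpoints. We forbid $w$ if $J(w)\cap S=\emptyset$. By compactness this happens exactly when finitely many of the listed intervals of $\R\setminus S$ cover $J(w)$. So the forbidden words can be listed by an algorithm. Again by compactness, a sequence avoids them if and only if one $s\in S$ serves for all its subwords.

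We apply the cited theorem and append three bits $\beta,\gamma,\kappa$ to each letter. We impose the additional rules
\begin{gather*}
\beta_{i+1,k}=\beta_{ik},\qquad \gamma_{i+1,k}=\gamma_{i,k+1},\\
\kappa_{i+1,k}-\kappa_{ik}=\gamma_{ik}-\alpha_{i},\qquad \kappa_{i,k+1}-\kappa_{ik}=\gamma_{ik}-\beta_{ik}.
\end{gather*}
Then $\gamma$ depends only on $i+k$. Summing the last two rules, we get the bound $2$ for the sums of $\gamma$ and the bound $3$ for those of $\beta$. A given $s\in S$ is realized with $\sigma_i:=\lfloor s(i+1)\rfloor-\lfloor si\rfloor$ by
\[
\alpha_i=\sigma_i,\quad \beta_k=\sigma_k,\quad \gamma_{ik}=\sigma_{i+k},\quad \kappa_{ik}=\lfloor s(i+k)\rfloor-\lfloor si\rfloor-\lfloor sk\rfloor .\qedhere
\]
\end{proof}

\subsection{The set $K$ and proof of Theorem~\ref{th3}(i)}

We number the letters of this system, and also its admissible blocks, by integers between $1$ and some $N$. A matrix of $K$ is specified by three \emph{labels} $a,b,c\in\Z_9$, two $2\times2$ matrices $T,T'$ and two bits $\alpha,\beta$. Its first $24$ rows are
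\[
1_{\{a=k\}}(1,0),\qquad 1_{\{b=k\}}(0,1),\qquad 1_{\{c=k\}}(1,1),\qquad k=1,\ldots,8,
\]
taken group by group. They are followed by the blocks $T$, $T'$ and $\diag(\alpha,\beta)$. The set $K$ consists of all such matrices satisfying the following conditions.

\begin{itemize}
\item[(K1)] $a+b+c\in\{0,1\}$ in $\Z_9$.
\item[(K2)] The entries of $T,T'$ are integers of modulus at most $8N$. If $a=8$, then $\alpha=0$. If $b=8$, then $\beta=0$.
\item[(K3)] If $a\ne8$ and $b\ne8$, then $T=\tau I$ for a letter $\tau$, and $\alpha=\alpha(\tau)$, $\beta=\beta(\tau)$.
\item[(K4)] If $a\ne3$ and $b\ne3$, then $T'=\tau'I$ for an admissible block $\tau'$.
\item[(K5)] If $a,b\notin\{3,8\}$, then $\tau$ is the entry of $\tau'$ in the position $(\iota(a),\iota(b))$. Here $\iota=0$ on $\{4,5,6,7\}$ and $\iota=1$ on $\{0,1,2\}$.
\end{itemize}

Consider the labels
\begin{equation}\label{grid}
a=\lfloor x\rfloor,\qquad b=\lfloor y\rfloor \pmod 9 .
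\end{equation}
For them, (K3) applies on the squares $R_{ik}:=(9i,9k)+(0,8)^2$, and (K4) applies on the squares $R'_{ik}:=R_{ik}+(4,4)$. The square $R'_{ik}$ meets the four squares $R_{i+p,k+q}$, $p,q\in\{0,1\}$. On these intersections $(\iota(a),\iota(b))=(p,q)$.

Let $t\in S$ and take a tiling with $s=t$. We use the labels (\ref{grid}) and $c=1-\lfloor x+y\rfloor$, so that (K1) holds. The first $24$ rows are then gradients of functions of $x$, of $y$ and of $x+y$.

Each point of $\Z^2$ lies in exactly one closed square $\overline{R_{ik}}$. At this point we give the next two components of $u$ the value $\tau_{ik}(z-(9i,9k))$. We extend them piecewise affinely, cutting each unit square along a diagonal. They are bounded, their gradient equals $\tau_{ik}I$ on $R_{ik}$, and its entries are everywhere integers of modulus at most $8N$. The next two components are built in the same way from the squares $R'_{ik}$ and the blocks of the tiling.

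The last two components are primitives of the functions
\begin{equation}\label{mark}
\alpha(x):=\sum_i\alpha_i1_{(9i,9i+8)}(x),\qquad \beta(y):=\sum_k\beta_k1_{(9k,9k+8)}(y).
\end{equation}
Then $\nabla u\in K$ almost everywhere, and $u-F_tz$ is bounded by Lemma~\ref{tile}. This proves (i). Applying (\ref{cut}) to $\e u(z/\e)$, we also get $F_t\in K^{\qc}$.

\subsection{Two rigidity lemmas}

An \emph{arc} is a set of consecutive residues in $\Z_9$. An \emph{edge} is an arc of two residues.

\begin{lemma}\label{ind}
Let $a,b,c$ be pairwise independent $\Z_9$-valued random variables with supports $\sS_a,\sS_b,\sS_c$, and let $a+b+c\in\{0,1\}$ almost surely. If one of them lies in some edge with probability greater than $\frac12$, then $\sS_a+\sS_b+\sS_c\subseteq\{0,1\}$. In particular, each support is contained in an edge.
\end{lemma}

\begin{proof}
By symmetry we may assume that $a\in\{k,k+1\}$ with probability greater than $\frac12$. Let $b_0\in\sS_b$. Since $a$ and $b$ are independent, the event $c\in\{-1,0,1\}-k-b_0$ has conditional probability greater than $\frac12$ given $b=b_0$. Since $c$ and $b$ are independent, its unconditional probability is the same. Hence any two of these arcs intersect, and any two elements of $\sS_b$ are at distance at most $2$. So $\sS_b$ lies in an arc of three residues. The same holds for $\sS_c$.

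For $a_0\in\sS_a$ and a fixed $b_0\in\sS_b$, the event $a=a_0$, $b=b_0$ has positive probability. Hence $\sS_a\subseteq\{0,1\}-b_0-\sS_c$, and $\sS_a$ lies in an arc of four residues.

We lift the three arcs to intervals of integers. The sum $\sigma$ of the lifted variables ranges in an interval of length $7$. Such an interval meets only one of the sets $\{9m,9m+1\}$. After shifting one lift, we have $\sigma\in\{0,1\}$ almost surely, and so $\E\,\sigma(\sigma-1)=0$. This expectation involves only pair distributions. It therefore also vanishes for three fully independent variables with the same individual distributions. Since $\sigma(\sigma-1)\geqslant0$ on the integers, the claim follows.
\end{proof}

\begin{lemma}\label{clock}
Let $\sS_a,\sS_b,\sS_c$ be measurable maps from $\R$ into the non-empty subsets of $\Z_9$, and let
\begin{equation}\label{sum}
\sS_a(x)+\sS_b(y)+\sS_c(x+y)\subseteq\{0,1\}\quad\text{for almost all }(x,y).
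\end{equation}
Then there are real $\lambda,x_0,y_0$ such that, for almost all $x$ and $y$, the sets $\sS_a(x)$ and $\sS_b(y)$ consist of residues of integers from $\lambda x+x_0+[-1,0]$ and from $\lambda y+y_0+[-1,0]$, respectively.
\end{lemma}

\begin{proof}
Choose measurable selections $f,g,h$ of the three maps. We first lift them to $\Z$. Write $\omega^r:=e^{2\pi ir/9}$. The function
\[
x\mapsto\int_0^1\omega^{\frac12-g(y)-h(x+y)}\,dy
\]
is continuous. For almost all $x$ its value lies on the segment with the endpoints $\omega^{f(x)\pm1/2}$. Hence it never vanishes, and it is a positive multiple of $\omega^{\theta_f(x)}$ with a continuous real function $\theta_f$. So $f$ has an integer lift $\tilde f$ with $|\tilde f-\theta_f|\leqslant\frac12$ almost everywhere. We construct $\theta_g,\tilde g$ and $\theta_h,\tilde h$ in the same way.

The continuous function $\theta_f(x)+\theta_g(y)+\theta_h(x+y)$ takes values in $[-\frac32,\frac52]+9\Z$, and hence in one of these intervals. After adding a multiple of $9$ to $\tilde f$ and $\theta_f$, we obtain
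\begin{equation}\label{lift}
\tilde f(x)+\tilde g(y)+\tilde h(x+y)\in\{0,1\}\quad\text{almost everywhere}.
\end{equation}

We compare (\ref{lift}) at $x$ and at $x+r$. Since $\tilde f$ is locally essentially bounded, the function $\tilde h(\cdot+r)-\tilde h$ is bounded in $L_\infty(\R)$ locally uniformly in $r$. Let $\mathfrak m$ be a translation invariant mean on $L_\infty(\R)$, for instance an ultrafilter limit of the means over $[-R,R]$. The function $r\mapsto\mathfrak m(\tilde h(\cdot+r)-\tilde h)$ is additive and locally bounded. So it equals $-\lambda r$ for some $\lambda$. It follows that $\tilde g+\tilde h(x+\cdot)\in L_\infty(\R)$ for every $x$, and that its mean equals $1-\lambda x-x_0$ for some $x_0$.

For almost every $x$, each element of $\sS_a(x)$ has a lift $\tilde a$ with $|\tilde a-\tilde f(x)|\leqslant1$. By (\ref{sum}) and (\ref{lift}), $\tilde a+\tilde g(y)+\tilde h(x+y)\in\{0,1\}$ for almost all $y$. Applying $\mathfrak m$, we get $\tilde a\in\lambda x+x_0+[-1,0]$. The argument for $\sS_b$ is the same, with the same $\lambda$.
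\end{proof}

\subsection{Proof of Theorem~\ref{th3}(ii)}

A matrix $F\in\conv K$ defines a probability vector on $\Z_9$ by $p_k=F_{k1}$ for $k=1,\ldots,8$ and $p_0=1-p_1-\dots-p_8$. Let $\mu(F):=\max_k(p_k+p_{k+1})$. This function is continuous and convex, and it equals $1$ on $K$. Let $F^\sharp$ denote the last $2\times2$ block of $F$. We shall prove that
\begin{equation}\label{claim}
\bar F\in K^{\qc},\quad\mu(\bar F)<\tfrac34\qquad\Longrightarrow\qquad \bar F^\sharp=\tfrac89sI\ \text{ for some }s\in S .
\end{equation}
This implies (ii). Indeed, if $\bar F\in K^{\qc}$ and $|\bar F-F_t|\leqslant\frac1{10}$, then $\mu(\bar F)\leqslant\frac29+\frac4{10}<\frac34$. Hence $|\bar F-F_t|\geqslant\frac89\dist(t,S)$.

Let $\bar F$ satisfy the assumptions in (\ref{claim}). We write $\bar F^\sharp=\diag(\bar\alpha,\bar\beta)$ and put
\[
\vartheta:=\tfrac12(\bar\alpha+\bar\beta),\qquad \Phi(F):=\det(F^\sharp-\vartheta I),\qquad\text{so that}\quad \Phi(\bar F)=-\tfrac14(\bar\alpha-\bar\beta)^2 .
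\]
There are maps $u_j=\bar Fz+\varphi_j$ with periodic $\varphi_j$, and periodic $K$-valued fields $F^j$, such that $\delta_j:=\la|\nabla u_j-F^j|^2\ra\to0$. Then $\la F^j\ra\to\bar F$. Since $\Phi$ is a null Lagrangian, also $\la\Phi(F^j)\ra\to\Phi(\bar F)$. Fix $\eta>0$.

\smallskip
\emph{Step 1: choice of a point.} Let $M:=1+\max_K|\Phi|$. Consider the maximal dyadic squares in the unit square on which the mean of $\Phi(F^j)$ exceeds $\Phi(\bar F)+\eta$. Their total area is at most
\[
\frac{\la\Phi(F^j)\ra+M}{\Phi(\bar F)+\eta+M},
\]
and this quotient has a limit less than $1$. By the weak type inequality, the maximal function of $|\nabla u_j-F^j|^2$ exceeds $\delta_j^{1/2}$ only on a subset of the unit square of area $O(\delta_j^{1/2})$. So for large $j$ there is a Lebesgue point $z_j$ of $F^j$ such that
\begin{align}
&\la\Phi(F^j)\ra_Q\leqslant\Phi(\bar F)+\eta&&\text{for all dyadic squares }Q\ni z_j,\label{dy}\\
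&\la|\nabla u_j-F^j|^2\ra_Q\leqslant\delta_j^{1/2}&&\text{for all squares $Q$ centred at }z_j.\label{mx}
\end{align}
For dyadic squares of side at least $1$, inequality (\ref{dy}) follows from periodicity.

\smallskip
\emph{Step 2: choice of a scale.} Let $Q_j(r)$ be the square of side $r$ centred at $z_j$. The function $r\mapsto\mu(\la F^j\ra_{Q_j(r)})$ is continuous and tends to $1$ as $r\to0$. As $r\to\infty$ it tends to $\mu(\la F^j\ra)$, which is less than $\frac34$ for large $j$. We choose $r_j$ at which it equals $\frac34$, and put
\[
v_j(z):=r_j^{-1}u_j(z_j+r_jz)+\text{const},\qquad G^j(z):=F^j(z_j+r_jz).
\]
By (\ref{mx}), $\nabla v_j-G^j\to0$ in $L_{2,loc}(\R^2)$. We choose the constants and a subsequence so that $v_j\rightharpoonup v$ in $W^1_{2,loc}(\R^2)$, and so that the indicator of $\{G^j=F\}$ converges weakly-$*$ to a function $\nu_z(F)$ for each $F\in K$.

For almost every $z$, $\nu_z$ is a probability measure on $K$ with the mean $\nabla v(z)$. Moreover,
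\begin{equation}\label{crit}
\mu\big(\la\nabla v\ra_{(-1/2,1/2)^2}\big)=\tfrac34 .
\end{equation}
The $2\times2$ minors of gradients are weakly continuous in the sense of distributions. Hence the $\nu_z$-mean of each minor equals the same minor of $\nabla v(z)$.

\smallskip
\emph{Step 3: the lattice.} We regard $a,b,c$ as random variables with respect to $\nu_z$. The minors formed by rows from different groups are $1_{\{a=k\}}1_{\{b=l\}}$, $1_{\{a=k\}}1_{\{c=l\}}$ and $-1_{\{b=k\}}1_{\{c=l\}}$, with $k,l\ne0$. Therefore $a,b,c$ are pairwise independent.

Each of the first eight rows of $\nabla v$ is a gradient with zero second component. So the distribution of $a$ depends only on $x$. Similarly, the distribution of $b$ depends only on $y$, and that of $c$ only on $x+y$. Let $\sS_a(x)$, $\sS_b(y)$, $\sS_c(x+y)$ be their supports.

By (\ref{crit}) and the convexity of $\mu$, there is a set of $x$ of positive measure for which $a$ lies in some edge with probability at least $\frac34$. By Fubini's theorem we can fix such an $x$ for which Lemma~\ref{ind} applies at $(x,y)$ for almost all $y$. Thus $\sS_b(y)$ lies in an edge for almost all $y$. Now Lemma~\ref{ind} applies at almost every point of the plane and gives (\ref{sum}).

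We apply Lemma~\ref{clock}. If $\lambda=0$, then almost all sets $\sS_a(x)$ lie in one edge, which contradicts (\ref{crit}). So $\lambda\ne0$, and for almost all $z$ we have $a=\lfloor\lambda x+x_0\rfloor$ and $b=\lfloor\lambda y+y_0\rfloor$ almost surely. We pass to the coordinates $\lambda z+(x_0,y_0)$ and multiply $v$ by $\lambda$. This preserves gradients and maps squares to squares. The labels $a,b$ are now given by (\ref{grid}).

\smallskip
\emph{Step 4: the tiling.} On $R_{ik}$ we have $T=\tau I$ almost surely, by (K3). The identity for the minor $\det T$ reads $\E\tau^2=(\E\tau)^2$. So $\tau=\tau(z)$ is not random. The two rows $(\tau,0)$ and $(0,\tau)$ are gradients on $R_{ik}$, and hence $\tau$ equals a constant letter $\tau_{ik}$ there. In the same way, $\tau'$ is a constant admissible block on each $R'_{ik}$. By (K5), this block is $(\tau_{i+p,k+q})_{p,q\in\{0,1\}}$. Thus $(\tau_{ik})$ is a tiling. Let $s\in S$ be given by Lemma~\ref{tile}.

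The block $(\nabla v)^\sharp$ is a diagonal gradient, so its entries depend only on $x$ and only on $y$, respectively. By (K2) and (K3), they are the functions (\ref{mark}). By Lemma~\ref{tile}, the mean of
\[
\Phi(\nabla v)=(\alpha(x)-\vartheta)(\beta(y)-\vartheta)
\]
over a square tends to $(\frac89s-\vartheta)^2$ as its side tends to infinity, uniformly in the position of the square.

\smallskip
\emph{Step 5: conclusion.} We return to the coordinates of Step~2. Given $R$, we use (\ref{dy}) for the dyadic square containing $z_j$ whose side lies in $[Rr_j,2Rr_j)$. After rescaling, a subsequence of these squares converges to a square of side at least $R$. Since $\Phi(G^j)\to\Phi(\nabla v)$ weakly-$*$, the mean of $\Phi(\nabla v)$ over this square is at most $\Phi(\bar F)+\eta$. Letting $R\to\infty$, we obtain
\[
\dist^2(\vartheta,\tfrac89S)\leqslant-\tfrac14(\bar\alpha-\bar\beta)^2+\eta .
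\]
Since $\eta$ is arbitrary and $S$ is closed, $\bar\alpha=\bar\beta\in\frac89S$. This proves (\ref{claim}) and Theorem~\ref{th3}.

\section{Approximation of resolvent}

Let $K$ be the set from Theorem~\ref{th3}. For $t\in S$, let $u$ be the map from part (i) of that theorem. We put $F:=\nabla u$ and
\[
g_\e(z):=\e u(z/\e)-F_tz,\qquad\text{so that}\qquad |g_\e|\leqslant C\e,\quad \nabla g_\e=F(\cdot/\e)-F_t .
\]

\subsection{Proof of Theorem~\ref{th1}}

We let $\cA:=\bA(K)$ and denote the points of $\R^{32}$ by $(z,\zeta)\in\R^2\times\R^{30}$.

Let $t\in S$ and $A(z,\zeta):=\bA(F(z))$. The operator
\[
(\mathcal U V)(z,\zeta):=V(z,\zeta+g_\e(z))
\]
is unitary in $L_2(\R^{32})$ and is an automorphism of $W_2^1(\R^{32})$. By the chain rule,
\[
\nabla_\zeta\,\mathcal UV=\mathcal U\nabla_\zeta V,\qquad \big(\nabla_z-F(z/\e)^T\nabla_\zeta\big)\mathcal UV=\mathcal U\big(\nabla_z-F_t^T\nabla_\zeta\big)V .
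\]
Hence $\cH(A(\cdot/\e))=\mathcal U\cH(A_t)\mathcal U^*$. With $R^0:=(\cH(A_t)+1)^{-1}$, the difference of the resolvents equals
\[
(\mathcal U-I)R^0\mathcal U^*+\big((\mathcal U-I)R^0\big)^*.
\]
Since $\|(\mathcal U-I)V\|_{L_2}\leqslant C\e\|\nabla_\zeta V\|_{L_2}$, we obtain (\ref{rate}). In particular, $A_t\in G(\cA)$.

Conversely, let $A_t\in G(\cA)$. Then there are periodic $K$-valued fields $F^j(z,\zeta)$ such that $\bA(F^j)^{\eff}\to A_t$. For $l=1,\ldots,30$, let $\theta^j_l$ solve the cell problem for $\xi=(F_t^Te_l,e_l)$. We have $A_t\xi\cdot\xi=1$ and $\la|e_l+\nabla_\zeta\theta_l^j|^2\ra=1+\la|\nabla_\zeta\theta_l^j|^2\ra$. Therefore
\[
\big\la\big|F_t^Te_l+\nabla_z\theta^j_l-(F^j)^T(e_l+\nabla_\zeta\theta^j_l)\big|^2\big\ra+\la|\nabla_\zeta\theta^j_l|^2\ra\to0 .
\]
So the map $\theta^j=(\theta_1^j,\ldots,\theta^j_{30})$ satisfies $\la|F_t+\nabla_z\theta^j-F^j|^2\ra\to0$. Fixing a suitable $\zeta$ for each $j$, we see that $F_t\in K^{\qc}$. By Theorem~\ref{th3}, $t\in S$. The last statement of the theorem follows from the classical description of $G(\cA)$ recalled in Section~2.1.

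\subsection{Proof of Theorem~\ref{th2}}

Let $t\in S$. The map $\mathcal J(u,v):=(u+vg_\e,v)$ is an automorphism of $W_2^1(\Omega;\mathbb C^{31})$, and $\|\mathcal J-I\|_{L_2\to L_2}\leqslant C\e$. We have
\[
\nabla(u+vg_\e)-vF(\cdot/\e)=\nabla u-vF_t+g_\e\otimes\nabla v .
\]
Hence the form $\mathfrak l_{F(\cdot/\e)}[\mathcal JU]+\|\mathcal JU\|^2_{L_2}$ differs from the coercive form $\mathfrak l_{F_t}[U]+\|U\|_{L_2}^2$ by $O(\e)\|U\|^2_{W_2^1}$. It follows that
\[
\mathcal J^{-1}(\cL(F(\cdot/\e))+1)^{-1}(\mathcal J^*)^{-1}=(\cL(F_t)+1)^{-1}+O(\e)
\]
in the operator norm in $L_2$. This gives the required estimate.

Conversely, let $\cL(F^j)$ with $K$-valued $F^j$ converge to $\cL(F_t)$ in the strong resolvent sense. The function $U^0:=(F_tz,1)$ lies in the kernel of $\cL(F_t)$. So the real functions $U^j=(u_j,v_j):=(\cL(F^j)+1)^{-1}U^0$ converge to $U^0$ in $L_2$, and
\[
\mathfrak l_{F^j}[U^j]=(U^0-U^j,U^j)_{L_2}\to0 .
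\]
Hence $u_j\to F_tz$ and $\nabla u_j-F^j=(\nabla u_j-v_jF^j)+(v_j-1)F^j\to0$ in $L_2(\Omega)$. By (\ref{cut}), $F_t\in K^{\qc}$, and so $t\in S$.

\section{Computation of $G$-closure}

In this section $d$ and the number $n$ of components are arbitrary. The constants $C$ depend only on them. Step functions give approximations of $G(\cA)$ from inside, and the difficulty is to approximate it from outside. We show that any test function can be replaced by a martingale with steps of bounded complexity, and then we bound the number of steps.

\subsection{Reduction to martingales}

Let $\cT$ be the triangulation of $\R^d$ by the hyperplanes $x_i\in\Z$ and $x_i-x_j\in\Z$. Up to translations it has $d!$ simplices, and $2^{-L}\cT$ refines it. Fix an integer $L\geqslant2$.

A \emph{step} is a random matrix $D=\nabla b$ on a simplex of $\cT$ with normalized Lebesgue measure. Here $b$ is continuous, is affine on the simplices of $2^{-L}\cT$, and vanishes on the boundary of the given simplex. The steps form a finite union of finite-dimensional linear spaces, and
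\begin{equation}\label{step}
\E D=0,\qquad |D|^2\leqslant2^{Ld}\,\E|D|^2 .
\end{equation}

\begin{lemma}\label{mart}
For each periodic $\varphi:\R^d\to\R^n$ there is a martingale $M_j$ with $M_0=0$ and with the following properties. Conditionally on the past, each increment is distributed as a step. The limit $M_\infty$ satisfies $\E|M_\infty|^2\leqslant\la|\nabla\varphi|^2\ra$. There is a random matrix $Z$ distributed as $\nabla\varphi$ such that
\[
\E|M_\infty-Z|^2\leqslant\epsilon_L\la|\nabla\varphi|^2\ra,\qquad \epsilon_L:=CL^{-1}\log L .
\]
\end{lemma}

\begin{proof}
Replacing $\varphi$ by $2^{-L}\varphi(2^Lx)$ does not change the distribution of $\nabla\varphi$. So we may assume that $\varphi$ contains only harmonics $e_k=e^{2\pi ik\cdot x}$ with $|k|\geqslant2^L$. We put $Z:=\nabla\varphi$ on the torus.

For $y\in[0,1)^d$ and $m\in\{0,\ldots,L-1\}$, consider the meshes $\cT_j:=y+h_j\cT$, where $h_j:=2^{-m-jL}$ and $j\geqslant0$. Let $\mathcal B_j$ be the space of continuous periodic functions which are affine on the simplices of $\cT_{j+1}$ and vanish on the faces of $\cT_j$. These spaces are mutually orthogonal in the Dirichlet inner product. Let $\Pi_j$ be the orthogonal projections onto them, and let $\Pi:=\sum_j\Pi_j$. Then $M_j:=\sum_{l<j}\nabla\Pi_l\varphi$ is a martingale of the required kind, and $M_\infty=\nabla\Pi\varphi$.

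It remains to choose $y$ and $m$. The average of $I-\Pi$ over $y$ commutes with translations, so it is diagonal in the Fourier basis. Hence it suffices to show that the average of $\la|\nabla(e_k-\Pi e_k)|^2\ra$ over $y$ and $m$ is at most $|k|^2CL^{-1}\log L$.

For all but $C\log L$ values of $m$ there is $j$ with $h_j|k|\geqslant L$ and $h_{j+1}|k|\leqslant1/L$. For such $m$, take a smooth periodic cut-off $\chi$ which vanishes on the faces of $\cT_j$, equals $1$ outside their $C|k|^{-1}$-neighbourhood, and satisfies $|\nabla^r\chi|\leqslant C|k|^r$ for $r\leqslant2$. Then $\la|\nabla((1-\chi)e_k)|^2\ra\leqslant C|k|^2/L$. The nodal interpolant of $\chi e_k$ on $\cT_{j+1}$ belongs to $\mathcal B_j$, and its gradient differs from $\nabla(\chi e_k)$ by at most $Ch_{j+1}|k|^2\leqslant C|k|/L$. For the other values of $m$ we use $\|I-\Pi\|\leqslant1$.
\end{proof}

\begin{lemma}\label{comp}
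Let $w:\R^{n\times d}\to[0,1]$ be a computable $1$-Lipschitz function, and let $\eta>0$ be rational. Then
\[
W(F):=\inf_{\varphi\ \text{periodic}}\la w(F+\nabla\varphi)+\eta|\nabla\varphi|^2\ra
\]
can be computed with any prescribed accuracy, uniformly in $w$, $\eta$ and rational $F$.
\end{lemma}

\begin{proof}
We define
\[
\cR V(F):=\inf_{D\ \text{step}}\E\big[V(F+D)+\eta|D|^2\big].
\]
The functions $\cR^lw$ are $1$-Lipschitz, take values in $[0,1]$ and do not increase with $l$. They are computable, since the infimum can be restricted to the compact finite-dimensional set $\eta\E|D|^2\leqslant1$.

By Dacorogna's formula \cite[Ch.~6]{Da}, $W+\eta|\cdot|^2$ is the quasiconvex envelope of $w+\eta|\cdot|^2$. Hence $W\leqslant\cR W$, and so $W\leqslant\cR^kw$ for all $k$. We need an explicit converse bound.

Let $\bar V:=k^{-1}\sum_{l=0}^{k-1}\cR^lw$. Then $\cR^kw\leqslant\bar V\leqslant w$, and for each step
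\[
\E\big[\bar V(F+D)+\eta|D|^2\big]\geqslant k^{-1}\sum_{l=1}^k\cR^lw(F)\geqslant\bar V(F)-k^{-1}.
\]
Let $V$ be a mollification of $\bar V$ on a scale $r$, so that $|V-\bar V|\leqslant r$ and $|\nabla^3V|\leqslant Cr^{-2}$. It satisfies the same inequality:
\[
\Delta(D):=\E\big[V(F+D)+\eta|D|^2\big]-V(F)\geqslant-k^{-1}.
\]
Put $\sigma^2:=\E|D|^2$. By (\ref{step}) and Taylor's formula, $|\Delta(D)-q(D)|\leqslant C_1\sigma^3$, where $q$ is homogeneous of degree two in $D$ and $C_1:=Cr^{-2}2^{Ld/2}$.

Let $\sigma_0:=k^{-1/3}$. If $\sigma\geqslant\sigma_0$, then $\Delta(D)\geqslant-k^{-1/3}\sigma^2$. If $0<\sigma<\sigma_0$, we apply the last two estimates to the step $\sigma_0D/\sigma$ and get $q(D)\geqslant-(1+C_1)k^{-1/3}\sigma^2$. In both cases
\[
\Delta(D)\geqslant-(1+2C_1)k^{-1/3}\,\E|D|^2 .
\]

In the definition of $W$ it suffices to consider $\varphi$ with $\la|\nabla\varphi|^2\ra\leqslant1/\eta$. We sum the last inequality along the martingale $F+M_j$ from Lemma~\ref{mart} and obtain
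\[
V(F)\leqslant\E V(F+M_\infty)+\big(\eta+(1+2C_1)k^{-1/3}\big)\la|\nabla\varphi|^2\ra .
\]
We now use $V\leqslant w+r$ and the Lipschitz property of $w$, and minimize over $\varphi$. This gives
\[
0\leqslant\cR^kw(F)-W(F)\leqslant2r+(\epsilon_L/\eta)^{1/2}+(1+2C_1)k^{-1/3}\eta^{-1}.
\]
Choosing $r$ and $L$, and then $k$, we make the right hand side as small as required.
\end{proof}

\subsection{Proof of Theorem~\ref{th4}}

Choose rational $0<\Lambda_0\leqslant\Lambda$ such that $\Lambda_0\leqslant A\leqslant\Lambda$ for all $A\in\cA$. Let $B$ be a symmetric matrix. With a periodic map $\varphi=(\theta_k,\psi_{ijk})$, $1\leqslant i,j,k\leqslant d$, we associate the matrix fields
\[
X_{ik}:=\delta_{ik}+\partial_i\theta_k,\qquad J_{ik}:=B_{ik}+\sum_j\partial_j(\psi_{ijk}-\psi_{jik}).
\]
The columns of $X$ are gradients, the columns of $J$ are divergence free, and $\la X\ra=I$, $\la J\ra=B$. We put
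\[
w_B(\nabla\varphi):=\min\Big\{1,\ c_0\min_{A\in\cA}|J-AX|\Big\},
\]
where a rational $c_0>0$ is chosen to make $w_B$ a $1$-Lipschitz function. Let $W_\eta(B)$ be the value $W(0)$ from Lemma~\ref{comp} for $w=w_B$. It is computable and $c_0$-Lipschitz in $B$. With $C_0:=d(1+\Lambda^2)\Lambda/\Lambda_0$, we claim that
\begin{equation}\label{char}
B\in G(\cA)\quad\Longleftrightarrow\quad W_\eta(B)\leqslant C_0\eta\ \text{ for all rational }\eta>0 .
\end{equation}

Let $B=A^{\eff}$ for a periodic $\cA$-valued field $A$. We take the solutions $\theta_k$ of the cell problems and $\psi_{ijk}:=\partial_j\Delta^{-1}(AX-B)_{ik}$. Then $J=AX$ and $\la|\nabla\varphi|^2\ra\leqslant C_0$. So $W_\eta(B)\leqslant C_0\eta$, and by continuity this holds on all of $G(\cA)$.

Conversely, assume the right hand side of (\ref{char}). As $\eta\to0$, we find maps $\varphi_\eta$ with $\la|\nabla\varphi_\eta|^2\ra\leqslant C_0+1$ and $\la w_B(\nabla\varphi_\eta)\ra\to0$. Let $A^\eta(x)\in\cA$ minimize $|J-AX|$ at $x$. The residual $J-A^\eta X$ is bounded in $L_2$ and tends to zero in measure. Hence it tends to zero in $L_q$ for each $q<2$. Let $\hat X$ be the field $X$ built from the solutions of the cell problems for $A^\eta$. By Meyers' estimate \cite{Me}, it is bounded in $L_p$ for some $p>2$, uniformly in $\eta$. Therefore
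\[
B-(A^\eta)^{\eff}=\la\hat X^T(J-A^\eta X)\ra\to0 ,
\]
and (\ref{char}) is proved.

By (\ref{char}) and Lemma~\ref{comp}, an algorithm lists rational open balls whose union is the complement of $G(\cA)$. So $G(\cA)$ is effectively closed.

Next, consider the periodic $\cA$-valued fields which are constant on the cubes of some dyadic grid. Their effective matrices are dense in $G(\cA)$, since $A^{\eff}$ is continuous under convergence of $A$ in measure. Each of them is computable, since the Ritz approximations of the cell problem and of its dual converge to it from above and from below. We list rational symmetric matrices $B_1,B_2,\ldots$ approximating these effective matrices to within $\delta/2$.

The open $\delta$-balls centred at the $B_m$, together with the balls from the first list, cover the compact set $\{B:0\leqslant B\leqslant\Lambda\}$. We generate both lists until finitely many balls cover it, which can be checked algorithmically. The matrices $B_m$ generated by that time form the required approximation. This completes the proof.

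\begin{thebibliography}{99}

\bibitem{AS} N.~Aubrun, M.~Sablik, Simulation of effective subshifts by two-dimensional subshifts of finite type, Acta Appl. Math. 126 (2013), 35--63.

\bibitem{Be} R.~Berger, The undecidability of the domino problem, Mem. Amer. Math. Soc. 66 (1966).

\bibitem{BS} M.Sh.~Birman, T.A.~Suslina, Second order periodic differential operators. Threshold properties and homogenization, St. Petersburg Math. J. 15 (2004), 639--714.

\bibitem{BLR} M.~Blum, M.~Luby, R.~Rubinfeld, Self-testing/correcting with applications to numerical problems, J. Comput. System Sci. 47 (1993), 549--595.

\bibitem{Bor} D.I.~Borisov, Homogenization for operators with arbitrary perturbations in coefficients, arXiv:2206.09331.

\bibitem{CPW} T.S.~Cubitt, D.~P\'erez-Garc\'{\i}a, M.M.~Wolf, Undecidability of the spectral gap, Nature 528 (2015), 207--211.

\bibitem{Da} B.~Dacorogna, Direct Methods in the Calculus of Variations, 2nd ed., Springer, 2008.

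\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen, Fixed-point tile sets and their applications, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem{HM} M.~Hochman, T.~Meyerovitch, A characterization of the entropies of multidimensional shifts of finite type, Ann. of Math. 171 (2010), 2011--2038.

\bibitem{Hy} D.H.~Hyers, On the stability of the linear functional equation, Proc. Nat. Acad. Sci. USA 27 (1941), 222--224.

\bibitem{ZKO} V.V.~Jikov, S.M.~Kozlov, O.A.~Oleinik, Homogenization of Differential Operators and Integral Functionals, Springer, 1994.

\bibitem{Ka} J.~Kari, A small aperiodic set of Wang tiles, Discrete Math. 160 (1996), 259--264.

\bibitem{Kri} J.~Kristensen, On the non-locality of quasiconvexity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 1--13.

\bibitem{Kr} N.V.~Krylov, On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients, Probab. Theory Related Fields 117 (2000), 1--16.

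\bibitem{Me} N.G.~Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{Mil} G.W.~Milton, The Theory of Composites, Cambridge University Press, 2002.

\bibitem{Mu} S.~M\"uller, Variational models for microstructure and phase transitions, Lecture Notes in Math. 1713, Springer, 1999, 85--210.

\bibitem{NTV} F.~Nazarov, S.~Treil, A.~Volberg, The $Tb$-theorem on non-homogeneous spaces, Acta Math. 190 (2003), 151--239.

\bibitem{Ra} U.~Raitums, On the local representation of $G$-closure, Arch. Ration. Mech. Anal. 158 (2001), 213--234.

\bibitem{Sv} V.~\v{S}ver\'ak, Rank-one convexity does not imply quasiconvexity, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

\bibitem{Tar} L.~Tartar, The General Theory of Homogenization, Springer, 2009.

\bibitem{ZhP} V.V.~Zhikov, S.E.~Pastukhova, Operator estimates in homogenization theory, Russian Math. Surveys 71 (2016), 417--511.

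\end{thebibliography}

\end{document}
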